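\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\NL}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\supp}{supp}

\title[Nonlinear Rigidity without Entropy]
{Nonlinear Rigidity of $\times a$-Invariant Measures without Entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

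\begin{document}

\begin{abstract}
We consider measures on the circle that are invariant under $T_a(x)=ax \bmod 1$. We show that if such a measure is singular and has no atoms, then its image under any $C^2$ map with nonvanishing second derivative is singular to every $T_b$-invariant measure. The integers $a,b\ge2$ are arbitrary, and the measures may be non-ergodic and of zero entropy. This removes the entropy hypothesis from the nonlinear case of Hochman's geometric rigidity theorems. In particular, the analogue of Furstenberg's $\times a,\times b$ conjecture holds once one of the two maps is conjugated by a real analytic diffeomorphism that is not an isometry.
\end{abstract}

\maketitle

\section{Introduction}

Let $\T=\R/\Z$, and for an integer $a\ge2$ let
$$
T_a:\T\to\T,\qquad T_a(x)=ax \bmod 1.
$$
We write $f\mu$ for the image of a measure $\mu$ under a map $f$, and $\mu\perp\nu$ for mutual singularity. A measure is \emph{singular continuous} if it has no atoms and is singular to Lebesgue measure. Every $T_a$-invariant measure is the sum of a multiple of Lebesgue measure, a measure carried by periodic orbits, and a singular continuous invariant measure. The last class is very large. Besides measures of positive entropy, such as biased Bernoulli measures, it contains many of zero entropy, such as Sturmian measures.

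Since $T_a$ is affine, one expects a singular continuous invariant measure to remember the affine structure of the circle. A curved image of it should then have no part in common with any invariant measure. Hochman \cite{Hoc12} proved this for ergodic measures of positive entropy, and raised the possibility that entropy is not needed. We prove it for all invariant measures.

\begin{theorem}\label{th:main}
Let $a,b\ge2$ be integers. Let $\mu$ be a singular continuous $T_a$-invariant probability measure, and let $\nu$ be any $T_b$-invariant probability measure. Let $U\subset\T$ be open, and let $f:U\to\T$ be a $C^2$ map with $f''(x)\neq0$ for all $x\in U$. Then
$$
f(\mu|_U)\perp\nu .
$$
\end{theorem}

The examples $\mu=\nu=\delta_0$ and $\mu=\nu=\mathrm{Leb}$ show that $\mu$ must be singular continuous. The condition on $f''$ cannot be dropped either, because $T_3\mu$ is $T_2$-invariant whenever $\mu$ is.

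We give three consequences. The first concerns the smooth symmetries of an invariant measure.

\begin{corollary}\label{cor:symmetry}
Let $\mu$ be a singular continuous $T_a$-invariant probability measure. Let $g:\T\to\T$ be a Borel map with $g\mu\ll\mu$, and suppose that $g$ is $C^2$ on an open arc $V$. Then $g''=0$ on $V\cap\supp\mu$. If $g$ is real analytic on $V$ and $\mu(V)>0$, then $g$ is affine on $V$.
\end{corollary}

The second is Furstenberg's conjecture, in the strong form of mutual singularity, after a nonlinear change of coordinates in one of the two maps.

\begin{corollary}\label{cor:conjugate}
Let $a,b\ge2$, and let $h$ be a $C^2$ diffeomorphism of $\T$ such that $h''$ has at most countably many zeros; for example, any real analytic diffeomorphism that is not an isometry. Put $S=h^{-1}\circ T_b\circ h$. Then every singular continuous $T_a$-invariant measure is singular to every $S$-invariant measure. Moreover, every probability measure invariant under both $T_a$ and $S$ is purely atomic.
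\end{corollary}

In the third, the second map need not be conjugate to a linear one, nor even expanding.

\begin{corollary}\label{cor:analytic}
Let $g:\T\to\T$ be a real analytic map such that no iterate $g^k$, $k\geq1$, is affine; for example, any real analytic expanding map that is not affine. Then every $g$-invariant probability measure is singular to every singular continuous $T_a$-invariant measure, for every $a\ge2$.
\end{corollary}

\begin{remark}
Theorem \ref{th:main} says nothing about affine $f$. For $f=\mathrm{id}$ and multiplicatively independent $a,b$, its conclusion would imply Furstenberg's original conjecture, which we do not prove.
\end{remark}

\subsection{Background and motivation}

Let $a,b$ be multiplicatively independent. Furstenberg \cite{Fur67} showed that an infinite closed set invariant under $T_a$ and $T_b$ is the whole circle. His conjecture asserts that Lebesgue measure is the only non-atomic probability measure invariant under both maps. Rudolph \cite{Rud90} and Johnson \cite{Joh92} proved this for ergodic measures of positive entropy. For coprime $a,b$, Host \cite{Hos95} showed that typical points of a $T_a$-ergodic measure of positive entropy are normal in base $b$.

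Hochman \cite{Hoc12} found that this rigidity is local and geometric. Let $\mu$ be $T_a$-ergodic with $0<\dim\mu<1$, and let $f$ be a diffeomorphism. His Theorem 1.1 states that if $f\mu$ and $\mu$ are equivalent on a set $E$, then $|f'|$ is a rational power of $a$ at $\mu$-almost every point of $f^{-1}E$. A similar statement holds for two $T_a$-ergodic measures. He deduced that a piecewise analytic map preserving $\mu$ is piecewise affine near $\supp\mu$. For independent $a,b$ and $f\in C^2$, he proved that $f\mu$ is singular to every $T_b$-ergodic measure of intermediate dimension. Hochman and Shmerkin \cite[Theorem 1.10]{HS15} strengthened this last result to normality in base $b$ of $f\mu$-almost every point. These proofs use the scenery flow, which is trivial in dimension zero.

In \cite[\S1.2]{Hoc12}, Hochman speculates that his Theorem 1.1 holds without the entropy assumption, and notes that this would imply Furstenberg's conjecture. Where $f''\ne0$, the derivative takes each value only countably often, so the speculated statement says that $f\mu\perp\mu$ there. Theorem \ref{th:main} proves this. For real analytic maps, only the affine case of his question remains. Corollaries \ref{cor:symmetry} and \ref{cor:conjugate} are entropy-free counterparts of \cite[Corollaries 1.2 and 1.5]{Hoc12}.

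Few results are available in zero entropy. Hochman studied smooth symmetries of closed invariant sets, including zero-dimensional ones, by a topological version of the scenery flow \cite{Hoc18}. He recently proved that typical points of a non-atomic $T_a$-ergodic measure have dense $T_b$-orbits when $a,b$ are independent \cite{Hoc26}. Neither result gives singularity of measures.

Tong \cite{Ton26} considered a locally bi-Lipschitz circle map $f$ and a $C^{1+\alpha}$ expanding map $g$. He showed, with no entropy assumption, that for $t$ outside a set of Hausdorff dimension zero the maps $f+t$ and $g$ have no common invariant probability measure except possibly Lebesgue measure. Our results concern a given map rather than a typical one, and they exclude partial overlap as well as joint invariance. For instance, if $g=T_a$ and $f$ is real analytic and not affine, Corollary \ref{cor:symmetry} rules out a common singular continuous invariant measure for every $t$.

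\subsection{Outline of the proof}

The main new ingredient is a counting argument for triples of points, which handles dimension zero.

\medskip
\noindent\textbf{Reduction to two cases.}
If the theorem fails, there is a nonzero measure $\sigma$ with $\sigma\le\mu$ and $f\sigma\le\nu$. The local dimension of $\mu$ at $x$ then equals that of $\nu$ at $f(x)$ for $\sigma$-almost every $x$. After restriction, this common dimension is either zero or confined to a compact subinterval of $(0,1)$.

\medskip
\noindent\textbf{Transversality.}
Put $\mu$ and $\nu$ on two copies of the circle. At each step we apply $T_a$ or $T_b$, and then we may change copies by $f^{\pm1}$. Each word $\omega$ of such choices gives a composition $F_\omega$. The quantity $F_\omega''/(F_\omega')^2$ is bounded away from zero if the last step changed copies, and is small otherwise. It follows that two different words cannot carry almost the same triple of points to the same triple. Separating the branches of a symbolic tree by derivatives is a known device for solenoidal attractors; see Tsujii \cite{Tsu01} for first derivatives and Leclerc and Ren \cite{LR26} for higher ones. Here the separation is elementary and is proved directly.

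\medskip
\noindent\textbf{Case I: dimension zero.}
A point may change copies only on the set where $\sigma$ lives. This set is merely measurable, so nearby points need not admit the same words. We therefore change copies rarely, at a rate of order $1/L$, and use words of length $Lk$. A stationary Markov chain produces at least $L^{\beta k}e^{-O(k)}$ words, each admissible on a set of mass $e^{-O(k)}$. The number $\beta>0$ and the implied constants do not depend on $L$.

Since there are no atoms, each of these sets contains many separated triples. Since the dimension is zero, only $e^{O(k)}$ cells are needed to locate the triples with the precision that transversality requires. Triples from one product of cells have disjoint images under different words. For large $L$ the total mass of these images is too big.

\medskip
\noindent\textbf{Case II: positive dimension.}
By Taylor's formula, a block of base $b$ digits of $f(x)$ has the form $p+tw$. Here $w$ is a block of base $a$ digits of $x$, the number $t$ is a rescaling of $f'(x)$, and $p$ depends on the digits preceding $w$. Since $f''\ne0$, the slope $t$ is usually far from rationals of small denominator, and so $p$ takes many values. We obtain an additive convolution that does not grow, contrary to Shmerkin's inverse theorem \cite{Shm19}.

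This case is largely covered by the results quoted above. We include a short proof because it needs neither ergodicity nor any relation between $a$ and $b$. The use of inverse theorems to force dimension growth goes back to Hochman \cite{Hoc14}, and Tong \cite{Ton26} uses one for common invariant measures.

\subsection{Further discussion}

Our argument does not see the set $\{f''=0\}$, on which a smooth map can still have a non-constant derivative. In zero entropy, must $f'$ take only countably many values on the overlap of $\mu$ and $f^{-1}\nu$, up to a null set? One may also ask for a pointwise statement. If $\mu$ is non-atomic of zero entropy and $f''\neq0$, is $f(x)$ normal in base $b$ for $\mu$-almost every $x$?

\medskip
\noindent\textbf{Structure of the paper.}
Section \ref{sec:prelim} recalls the facts we quote. Section \ref{sec:reduction} derives Theorem \ref{th:main} and its corollaries from Propositions \ref{pro:zero} and \ref{pro:positive}. The transversality estimate is proved in Section \ref{sec:transversality}, and the two propositions in Sections \ref{sec:zero} and \ref{sec:positive}.

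\section{Preliminaries}\label{sec:prelim}

\subsection{Setup}

All measures are finite Borel measures. Derivatives of circle maps are taken in lifts, and short arcs are identified with real intervals. We write $B(x,r)$ for the open arc of radius $r$ about $x$, and $\|t\|$ for the distance from $t\in\R$ to $\Z$. When the base $a$ is fixed, the arcs $[ja^{-k},(j+1)a^{-k})$ are the \emph{cylinders of level $k$}, and $C_k(x)$ is the one containing $x$.

A local diffeomorphism of $\T$ sends atomic, singular continuous and absolutely continuous measures to measures of the same type. Hence, if it preserves a measure, it preserves each of these three parts.

\subsection{Local dimension}

The local dimension of a measure $\lambda$ at $x$ is
$$
d_\lambda(x)=\lim_{r\to0}\frac{\log\lambda(B(x,r))}{\log r},
$$
when the limit exists. By the differentiation theorem for measures \cite[Chapter 2]{Mat95}, if $d_\lambda$ exists $\lambda$-almost everywhere, then
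\begin{equation}\label{eq:restriction}
\sigma\le\lambda\quad\Longrightarrow\quad d_\sigma=d_\lambda\quad\sigma\text{-almost everywhere}.
\end{equation}

\begin{lemma}\label{lem:dimension}
Let $\lambda$ be a nonzero $T_a$-invariant measure.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For $\lambda$-almost every $x$, the local dimension exists and
$$
d_\lambda(x)=d_\lambda(T_ax)=\lim_{k\to\infty}\frac{-\log\lambda(C_k(x))}{k\log a}.
$$
\item If $\lambda$ is singular to Lebesgue measure, then $d_\lambda<1$ almost everywhere.
\item If $d_\lambda=0$ almost everywhere, then $T_a$ is injective on a Borel set of full measure.
\end{enumerate}
\end{lemma}

\begin{proof}
These facts are standard; see \cite{BW06,Wal82}. Normalize $\lambda$ to have mass one. By the Shannon--McMillan--Breiman theorem, the last limit in (i) exists almost everywhere. It equals $h(\lambda_x)/\log a$, where $\lambda_x$ is the ergodic component of $x$, so it is $T_a$-invariant.

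The ball $B(x,a^{-k})$ contains $C_k(x)$ and lies in the union of $C_k(x)$ and its two neighbours. The points for which a neighbour has more than $k^2$ times the mass of $C_k(x)$ form a set of measure at most $2k^{-2}$. The Borel--Cantelli lemma now gives (i).

Lebesgue measure is the only invariant probability measure of entropy $\log a$, which gives (ii). In (iii) the entropy of $\lambda$ is zero. It equals the conditional entropy of the first digit of $x$ given $T_ax$. Thus the first digit, and hence $x$, is almost everywhere a Borel function of $T_ax$.
\end{proof}

\subsection{The inverse theorem}

The next result is used only in Section \ref{sec:positive}. It is the part of \cite[Theorem 2.1]{Shm19} that we need, for $q=2$ and uniform measures; see also \cite[\S2.2]{RS20}. Convolutions and $\ell^2$ norms on the finite group $\delta\Z/\Z$ are taken with respect to counting measure.

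\begin{theorem}[Shmerkin]\label{th:inverse}
For every $\xi>0$ and $D_0\ge1$ there are an integer $D\ge D_0$ and $\varepsilon>0$ such that the following holds for all large integers $\ell$. Put $\delta=2^{-D\ell}$, and let $Z,P\subset\delta\Z/\Z$ be nonempty sets with
$$
\|\one_Z*\one_P\|_2\ge\delta^{\varepsilon}|Z|^{1/2}|P|.
$$
Then, after a rotation of the dyadic grid by a multiple of $\delta$, there are a nonempty set $Z'\subset Z$, integers $R_0,\dots,R_{\ell-1}$, and a set $\mathcal S\subset\{0,\dots,\ell-1\}$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Each dyadic arc of length $2^{-sD}$ that meets $Z'$ contains exactly $R_s$ dyadic arcs of length $2^{-(s+1)D}$ that meet $Z'$.
\item $R_s\ge2^{(1-\xi)D}$ for every $s\in\mathcal S$.
\item $D|\mathcal S|\ge\log_2|P|-\xi D\ell$.
\end{enumerate}
\end{theorem}

\section{Reduction of the main theorem to two cases}\label{sec:reduction}

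\begin{definition}
An \emph{overlap} is a quadruple $(\mu,\nu,f,\sigma)$ as follows. The measures $\mu$ and $\nu$ have mass at most one and are invariant under $T_a$ and $T_b$, respectively. The map $f$ is a $C^2$ diffeomorphism from an open arc $J$ onto an open arc, and $|f'|$ and $|f''|$ are bounded above and away from zero. Finally, $\sigma$ is a nonzero measure with compact support in $J$, and
$$
\sigma\le\mu,\qquad f\sigma\le\nu.
$$
\end{definition}

Diffeomorphisms preserve local dimension. So \eqref{eq:restriction} shows that in any overlap
\begin{equation}\label{eq:same-dimension}
d_\mu(x)=d_\sigma(x)=d_{f\sigma}(f(x))=d_\nu(f(x))\qquad\text{for $\sigma$-almost every }x.
\end{equation}

\begin{proposition}\label{pro:zero}
There is no overlap in which $\mu$ and $\nu$ are non-atomic and both have local dimension zero almost everywhere.
\end{proposition}

\begin{proposition}\label{pro:positive}
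Let $0<\alpha_0<\alpha_1<1$. There is no overlap in which $\mu$ and $\nu$ both have local dimension in $[\alpha_0,\alpha_1]$ almost everywhere.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:main}]
Suppose that $f(\mu|_U)$ and $\nu$ are not mutually singular. Then there is a Borel function $0\le\chi\le1$ such that $\chi\cdot f(\mu|_U)$ is nonzero and at most $\nu$. The measure $\sigma=(\chi\circ f)\,\mu|_U$ is nonzero and satisfies $\sigma\le\mu$ and $f\sigma\le\nu$.

Since $f''\ne0$, the critical points of $f$ are isolated, so they form a $\mu$-null set. Hence $\supp\sigma$ contains a point of $U$ at which $f'\neq0$. Restricting $f$ to a short arc about this point, and $\sigma$ to a smaller closed arc, we obtain an overlap. The measure $f\sigma$ has no atoms, so we may replace $\nu$ by its non-atomic part.

By Lemma \ref{lem:dimension}(ii), we have $\sigma\{d_\mu\in\Theta\}>0$ either for $\Theta=\{0\}$ or for some $\Theta=[\alpha_0,\alpha_1]\subset(0,1)$. Restrict $\mu$ and $\sigma$ to $\{d_\mu\in\Theta\}$, and restrict $\nu$ to $\{d_\nu\in\Theta\}$. By Lemma \ref{lem:dimension}(i) and \eqref{eq:same-dimension}, the result is again an overlap. By \eqref{eq:restriction}, both restricted invariant measures have local dimension in $\Theta$ almost everywhere. This contradicts Proposition \ref{pro:zero} or Proposition \ref{pro:positive}.
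\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:symmetry}]
Let $U=\{x\in V:g''(x)\ne0\}$. The measure $g(\mu|_U)$ is absolutely continuous with respect to $\mu$, and it is singular to $\mu$ by Theorem \ref{th:main}. So the open set $U$ is $\mu$-null and misses $\supp\mu$. If $\mu(V)>0$, then $V\cap\supp\mu$ is uncountable. For analytic $g$ this forces $g''\equiv0$ on $V$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:conjugate}]
Let $\mu$ be singular continuous and $T_a$-invariant, and let $\kappa$ be $S$-invariant. Then $h\kappa$ is $T_b$-invariant, and $\{h''\neq0\}$ has full $\mu$-measure. Theorem \ref{th:main} gives $h\mu\perp h\kappa$, that is, $\mu\perp\kappa$.

If a measure is invariant under both maps, its singular continuous part is therefore singular to itself, and so vanishes. Suppose that its absolutely continuous part is nonzero. By ergodicity of Lebesgue measure under $T_a$ and $T_b$, this part and its image under $h$ are both multiples of Lebesgue measure. Then $|h'|\equiv1$ and $h''\equiv0$, which is excluded.
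\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:analytic}]
Let $\kappa$ be $g$-invariant, and let $\mu$ be singular continuous and $T_a$-invariant. If they are not mutually singular, they are equivalent on a set $A$ with $\kappa(A)>0$. By Poincar\'e recurrence, $A'=A\cap g^{-k}A$ has positive measure for some $k\ge1$. Then
$$
g^k(\mu|_{A'})\ll g^k(\kappa|_{A'})\le\kappa|_A\ll\mu.
$$
But $(g^k)''$ has finitely many zeros, so $g^k\mu\perp\mu$ by Theorem \ref{th:main}. This is a contradiction.

For the example, suppose that $g$ is expanding and $g^k$ is affine. Differentiating $g\circ g^k=g^k\circ g$ gives $g'\circ g^k=g'$. Since $g^k$ has a dense orbit, $g'$ is constant.
\end{proof}

\section{Transversality}\label{sec:transversality}

In this section and the next, we fix an overlap $(\mu,\nu,f,\sigma)$. Multiplying the three measures by a common constant, we assume that $\mu(\T)+\nu(\T)=1$.

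\subsection{Admissible words}

Let $Y$ be the disjoint union of two copies of $\T$. A ball in $Y$ is always taken inside the copy that contains its centre. Let $T:Y\to Y$ act as $T_a$ on the first copy and as $T_b$ on the second. Let $\lambda$ be the probability measure that equals $\mu$ on the first copy and $\nu$ on the second. Then $T\lambda=\lambda$.

Let $V\subset Y$ consist of $J$ in the first copy and $f(J)$ in the second. Let $\phi:V\to V$ be the involution that equals $f$ on $J$ and $f^{-1}$ on $f(J)$.

Choose $c\in(0,1]$ and a compact set $A_*\subset J$ with $\sigma(A_*)>0$ on which both $d\sigma/d\mu$ and $(d(f\sigma)/d\nu)\circ f$ are at least $c$. Put
$$
A=A_*\cup\phi(A_*),\qquad \tau=\sigma|_{A_*}+\phi(\sigma|_{A_*}).
$$
Then $A$ is a compact subset of $V$, and
\begin{equation}\label{eq:tau}
\phi\tau=\tau\ne0,\qquad c\,\lambda|_A\le\tau\le\lambda|_A.
\end{equation}

Let $F_0=T$, and let $F_1=\phi\circ T$, defined on $T^{-1}V$. For a word $\omega=\omega_1\cdots\omega_n\in\{0,1\}^n$, write
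$$
\omega|_i=\omega_1\cdots\omega_i,\qquad s(\omega)=\omega_1+\dots+\omega_n,\qquad F_\omega=F_{\omega_n}\circ\dots\circ F_{\omega_1}.
$$
The set $X_\omega$ of points at which $\omega$ is \emph{admissible} is defined by
$$
X_\emptyset=Y,\qquad X_{\omega0}=X_\omega,\qquad X_{\omega1}=\{x\in X_\omega:T(F_\omega(x))\in A\}.
$$
By \eqref{eq:tau}, we have $F_1(\lambda|_{T^{-1}A})=\phi(\lambda|_A)\le c^{-1}\lambda$. Since $F_0\lambda=\lambda$, induction gives
\begin{equation}\label{eq:distortion}
F_\omega(\lambda|_{X_\omega})\le c^{-s(\omega)}\lambda.
\end{equation}

\subsection{The nonlinearity of a word}

For a $C^2$ local diffeomorphism $F$, put $\NL F=F''/(F')^2$. The chain rule reads
\begin{equation}\label{eq:chain}
\NL(G\circ F)=(\NL G)\circ F+\frac{\NL F}{G'\circ F}.
\end{equation}
By the assumptions on $f$, there is $M\ge1$ such that
$$
M^{-1}\le|\phi'|\le M,\qquad M^{-1}\le|\NL\phi|\le M\qquad\text{on }V.
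$$
Replacing $a$ and $b$ by powers preserves the invariance of $\mu$ and $\nu$ and does not change $M$. So we assume from now on that
$$
a,b\ge8M^3.
$$
Choose $r_*\in(0,1/4)$ such that $B(y,r_*)\subset V$ for all $y\in A$, and put
$$
\Lambda=M\max\{a,b\}/r_*\ge32M.
$$

\begin{lemma}\label{lem:nonlinearity}
Let $\omega\in\{0,1\}^n$, $x\in X_\omega$ and $1\le i\le n$. Then $F=F_{\omega|_i}$ is defined on $B(x,\Lambda^{-n})$ and maps this ball diffeomorphically onto an arc. On this ball, $1\le|F'|\le\Lambda^n$ and
$$
|\NL F|\le\frac1{4M}\quad\text{if }\omega_i=0,\qquad\qquad
\frac3{4M}\le|\NL F|\le2M\quad\text{if }\omega_i=1.
$$
\end{lemma}

\begin{proof}
We use induction on $i$. Both $|F_0'|$ and $|F_1'|$ lie between $1$ and $r_*\Lambda$. Hence $T\circ F_{\omega|_{i-1}}$ maps $B(x,\Lambda^{-n})$ into the ball of radius $r_*$ about the image of $x$. If $\omega_i=1$, that image lies in $A$, so the ball lies in $V$. This proves the assertions on the domain and on $F'$.

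By induction, $|\NL F_{\omega|_{i-1}}|\le2M$; for $i=1$ this map is the identity. Since $\NL T=0$, formula \eqref{eq:chain} gives
$$
|\NL(T\circ F_{\omega|_{i-1}})|\le\frac{2M}{8M^3}=\frac1{4M^2}.
$$
This settles the case $\omega_i=0$. If $\omega_i=1$, a second application of \eqref{eq:chain} shows that $\NL F$ differs from a value of $\NL\phi$ by at most $1/(4M)$.
\end{proof}

\begin{lemma}\label{lem:triple}
Let $I\subset Y$ be an arc of length at most $4\Lambda^{-4n}$. Let $\omega,\omega'\in\{0,1\}^n$ and $i\le n$ satisfy $\omega_i\ne\omega'_i$. Let $x_1,x_2,x_3\in I\cap X_\omega$ be distinct, let $x_1',x_2',x_3'\in I\cap X_{\omega'}$, and suppose that
$$
F_{\omega|_i}(x_l)=F_{\omega'|_i}(x'_l)\qquad\text{for }l=1,2,3.
$$
Then
$$
\sum_{l=1}^3\frac{|x_l'-x_l|}{\prod_{j\ne l}|x_l-x_j|}\ge\frac{\Lambda^{-2n}}{4M}.
$$
\end{lemma}

\begin{proof}
Let $F$ be the restriction of $F_{\omega|_i}$ to $B(x_1,\Lambda^{-n})$, and let $G$ be the restriction of $F_{\omega'|_i}$ to $B(x'_1,\Lambda^{-n})$. Both balls contain $I$. Put $y=F(x_1)=G(x_1')$. By Lemma \ref{lem:nonlinearity}, the image of $G$ contains $B(y,\Lambda^{-n})$, while $F(I)$ lies within distance $4\Lambda^{-3n}$ of $y$. So $\psi=G^{-1}\circ F$ is defined on $I$. It satisfies $\psi(x_l)=x_l'$ and $|\psi'|\ge\Lambda^{-n}$.

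Apply \eqref{eq:chain} to $F=G\circ\psi$. Since $\omega_i\ne\omega_i'$, Lemma \ref{lem:nonlinearity} gives
$$
|\NL\psi|=|G'\circ\psi|\cdot|\NL F-(\NL G)\circ\psi|\ge\frac1{2M}.
$$
Hence $|\psi''|\ge\Lambda^{-2n}/(2M)$ on $I$. By the mean value theorem for second divided differences, applied to $\psi-\mathrm{id}$, there is $z\in I$ with
$$
\sum_{l=1}^3\frac{x_l'-x_l}{\prod_{j\ne l}(x_l-x_j)}=\frac{\psi''(z)}2.
$$
The lemma follows.
\end{proof}

\section{Singularity I: The case of dimension zero}\label{sec:zero}

We keep the notation of Section \ref{sec:transversality}. We assume in addition that $\lambda$ has no atoms and that $d_\lambda=0$ almost everywhere, and we derive a contradiction.

\subsection{Abundance of admissible words}

Put $\beta=\tau(Y)/2>0$. For integers $L,k\ge1$, let
$$
\Omega_{L,k}=\{\omega\in\{0,1\}^{Lk}:s(\omega)\ge\beta k\}.
$$

\begin{lemma}\label{lem:words}
For every $L\ge1$ there are $\eta>0$, $k_0\ge1$ and a Borel set $Y_*\subset Y$ of positive measure such that
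$$
\sum_{\omega\in\Omega_{L,k}}L^{-s(\omega)}\one_{X_\omega}(x)\ge\eta\qquad\text{for all }x\in Y_*\text{ and }k\ge k_0.
$$
\end{lemma}

\begin{proof}
Let $p:Y\to[0,1]$ be a Borel version of $d\tau/d\lambda$ that vanishes outside $A$. Define a Markov chain as follows. Given $x_{i-1}$, let $\omega_i=1$ with probability $p(Tx_{i-1})/L$, and let $\omega_i=0$ otherwise. Then put $x_i=F_{\omega_i}(x_{i-1})$.

Let $x_0$ have law $\lambda$. Then $Tx_0$ has law $\lambda$, and $x_1$ has law
$$
\lambda-L^{-1}\tau+L^{-1}\phi\tau=\lambda.
$$
So $(\omega_i)_{i\ge1}$ is a stationary sequence with mean $2\beta/L$. By the ergodic theorem, its averages converge almost surely, and the limit is at least $2\beta/L$ with positive probability. Hence, for some $k_0$, the event
$$
\omega_1\cdots\omega_{Lk}\in\Omega_{L,k}\quad\text{for all }k\ge k_0
$$
has positive probability. Choose $\eta>0$ and a set $Y_*$ of positive measure such that this event has probability at least $\eta$ for the chain started at any $x\in Y_*$.

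For the chain started at $x$, the probability of a given initial word $\omega$ is at most $L^{-s(\omega)}$, and it is zero unless $x\in X_\omega$. This proves the lemma.
\end{proof}

\subsection{Choice of scales}

A measure of dimension zero may look like an atom over very long ranges of scales. We therefore choose radii according to mass. For $k$ so large that $e^{-4k}$ is smaller than the mass of each circle, let $r_k(x)>0$ be the least radius with
$$
\lambda\big(B(x,r_k(x))\big)=e^{-4k}.
$$
It exists because $\lambda$ has no atoms. The inclusion $B(x,r)\subset B(x',r+|x-x'|)$ shows that $r_k$ is $1$-Lipschitz on each circle.

\begin{lemma}\label{lem:scales}
For $\lambda$-almost every $x$, there are infinitely many $k$ with $r_{3k}(x)\le r_k(x)^3$.
\end{lemma}

\begin{proof}
Let $x\in\supp\lambda$ satisfy $d_\lambda(x)=0$, and put $t_k=-k^{-1}\log r_k(x)$. Then $r_k(x)\to0$, and the definition of $d_\lambda$ gives $4/t_k\to0$. Thus $t_k\to\infty$. If $r_{3k}(x)>r_k(x)^3$ for all large $k$, then $t_{3k}<t_k$ for all large $k$, which is impossible.
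\end{proof}

\subsection{Proof of Proposition \ref{pro:zero}}

By Lemma \ref{lem:dimension}(iii), $T$ is injective on a Borel set $Y_0$ of full measure. Let $Y_1$ be the set of points $x$ such that $F_\omega(x)\in Y_0$ for every finite word $\omega$ admissible at $x$. By \eqref{eq:distortion}, $\lambda(Y_1)=1$.

\medskip
\noindent\textbf{Step 1: Choice of $L$, $k$ and a set of starting points.}
Fix an integer $L$ with
\begin{equation}\label{eq:L}
(c^3L)^\beta\ge e^{48},
\end{equation}
and let $\eta,k_0,Y_*$ be given by Lemma \ref{lem:words}. For large $k$, put $n=Lk$ and $\varrho=\Lambda^{-4n}$. Let $E_k$ be the set of $x\in Y_*\cap Y_1$ such that
$$
r_{3k}(x)\le r_k(x)^3\qquad\text{and}\qquad\lambda(B(x,\varrho))\ge e^{-k/2}.
$$
Since $\log(1/\varrho)$ is a fixed multiple of $k$, the second condition holds for all large $k$ whenever $d_\lambda(x)=0$. By Lemma \ref{lem:scales}, almost every point of $Y_*$ therefore lies in infinitely many of the sets $E_k$. By the Borel--Cantelli lemma, $\lambda(E_k)\ge k^{-2}$ for infinitely many $k$. Fix such a $k\ge k_0$, large enough for the estimates below.

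A $2\varrho$-separated subset of $E_k$ has at most $e^{k/2}$ points. So $E_k$ is covered by at most $e^{k/2}$ arcs of length $4\varrho$. For one of these arcs, say $I$, the set $E=E_k\cap I$ satisfies
$$
\lambda(E)\ge k^{-2}e^{-k/2}\ge e^{-k}.
$$
Write $r=r_k$. For every $x\in E$ we have
\begin{equation}\label{eq:radii}
r(x)\le\varrho,\qquad\lambda\big(B(x,r(x))\big)=e^{-4k},\qquad\lambda\big(B(x,r(x)^3)\big)\ge e^{-12k}.
\end{equation}

\medskip
\noindent\textbf{Step 2: A partition of $E$ into few small cells.}
By the $5r$-covering lemma, there are disjoint balls $B(z,r(z)^3)$, with centres $z\in E$, such that the balls $B(z,5r(z)^3)$ cover $E$. By \eqref{eq:radii}, there are at most $e^{12k}$ of them. Since $r$ is $1$-Lipschitz, we have $r\ge r(z)/2$ on $B(z,5r(z)^3)$. We obtain a Borel partition $\mathcal Q$ of $E$ with
\begin{equation}\label{eq:cells}
|\mathcal Q|\le e^{12k},\qquad\operatorname{diam}Q\le80\,r(x)^3\quad\text{whenever }x\in Q\in\mathcal Q.
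\end{equation}

\medskip
\noindent\textbf{Step 3: Many words admit many separated triples.}
Put $E_\omega=E\cap X_\omega$ and
$$
\Omega=\{\omega\in\Omega_{L,k}:\lambda(E_\omega)\ge e^{-3k}\}.
$$
Integrating the inequality of Lemma \ref{lem:words} over $E$ gives
$$
\sum_{\omega\in\Omega_{L,k}}L^{-s(\omega)}\lambda(E_\omega)\ge\eta e^{-k}.
$$
The total weight of all words of length $n$ is
$$
\sum_{\omega\in\{0,1\}^n}L^{-s(\omega)}=(1+1/L)^{Lk}\le e^k.
$$
So the words outside $\Omega$ contribute at most $e^{-2k}$ to the first sum. Since $\lambda(E_\omega)\le1$, it follows that
\begin{equation}\label{eq:many}
\sum_{\omega\in\Omega}L^{-s(\omega)}\ge\eta e^{-k}-e^{-2k}\ge e^{-2k}.
\end{equation}

For $\omega\in\Omega$, define the set of separated triples
$$
S_\omega=\big\{(x_1,x_2,x_3)\in E_\omega^3:\ |x_l-x_j|\ge r(x_l)\text{ whenever }j\ne l\big\}.
$$
Write $\lambda^3$ for the product measure on $Y^3$. By \eqref{eq:radii}, each of the six conditions fails on a subset of $E_\omega^3$ of measure at most $e^{-4k}\lambda(E_\omega)^2$. Therefore
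\begin{equation}\label{eq:separated}
\lambda^3(S_\omega)\ge(1-6e^{-k})\lambda(E_\omega)^3\ge\tfrac12e^{-9k}.
\end{equation}

\medskip
\noindent\textbf{Step 4: Different words have disjoint images.}
Let $F_\omega$ act on triples coordinatewise. Fix a product $\mathbf Q=Q_1\times Q_2\times Q_3$ of cells of $\mathcal Q$. We claim that the sets
$$
F_\omega(S_\omega\cap\mathbf Q),\qquad\omega\in\Omega,
$$
are pairwise disjoint. They are Borel sets, because $F_\omega$ is a homeomorphism on $I$ by Lemma \ref{lem:nonlinearity}.

Suppose that $\omega\ne\omega'$, that $(x_l)\in S_\omega\cap\mathbf Q$ and $(x_l')\in S_{\omega'}\cap\mathbf Q$, and that $F_\omega(x_l)=F_{\omega'}(x_l')$ for $l=1,2,3$. Let $i$ be the last index with $\omega_i\ne\omega_i'$. The six points lie in $Y_1$, so all their intermediate images lie in $Y_0$. Both $F_0$ and $F_1$ are injective on the parts of their domains in $Y_0$. We may thus cancel the last $n-i$ maps, and we get
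$$
F_{\omega|_i}(x_l)=F_{\omega'|_i}(x_l')\qquad\text{for }l=1,2,3.
$$
The points $x_l$ and $x_l'$ lie in the same cell. Lemma \ref{lem:triple}, together with \eqref{eq:cells} and \eqref{eq:radii}, gives
$$
\frac{\Lambda^{-2n}}{4M}\le\sum_{l=1}^3\frac{80\,r(x_l)^3}{r(x_l)^2}\le240\,\Lambda^{-4n}.
$$
This is impossible, because $\Lambda^{2}\ge1024M^2$. The claim follows.

\medskip
\noindent\textbf{Step 5: Counting.}
By \eqref{eq:distortion},
$$
\lambda^3\big(F_\omega(S_\omega\cap\mathbf Q)\big)\ge c^{3s(\omega)}\lambda^3(S_\omega\cap\mathbf Q).
$$
For fixed $\mathbf Q$, Step 4 shows that the left sides add up to at most one as $\omega$ ranges over $\Omega$. There are at most $e^{36k}$ choices of $\mathbf Q$, so
$$
\sum_{\omega\in\Omega}c^{3s(\omega)}\lambda^3(S_\omega)\le e^{36k}.
$$
On the other hand, every $\omega\in\Omega$ has $s(\omega)\ge\beta k$. By \eqref{eq:L}, this gives $c^{3s(\omega)}\ge e^{48k}L^{-s(\omega)}$. Using \eqref{eq:many} and \eqref{eq:separated}, we find
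$$
\sum_{\omega\in\Omega}c^{3s(\omega)}\lambda^3(S_\omega)\ge e^{48k}\cdot e^{-2k}\cdot\tfrac12e^{-9k}=\tfrac12e^{37k}.
$$
The two bounds are incompatible, and Proposition \ref{pro:zero} is proved. \qed

\section{Singularity II: The case of positive dimension}\label{sec:positive}

\subsection{A flattening estimate}

The next lemma adapts an argument of Rossi and Shmerkin for porous sets \cite[\S3.2]{RS20} to sets that are porous at most scales.

\begin{lemma}\label{lem:flattening}
Let $\nu$ be a $T_b$-invariant measure of mass at most one, with $d_\nu\le\alpha_1<1$ almost everywhere. Let $\gamma,\zeta>0$. Then there are an integer $D\geq1$ and $\varepsilon>0$ such that the following holds for all large $\ell$, with $\delta=2^{-D\ell}$.

There is a Borel set $\mathcal G\subset\T$ with $\nu(\T\setminus\mathcal G)\le\zeta$ such that
$$
\|\one_Z*\one_P\|_2<\delta^\varepsilon|Z|^{1/2}|P|
$$
whenever $Z,P\subset\delta\Z/\Z$ are nonempty, $|P|\ge\delta^{-\gamma}$, and each point of $Z$ is within $\delta$ of a point of $\mathcal G$.
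\end{lemma}

\begin{proof}
Put $\xi=\min\{\gamma/2,(1-\alpha_1)/3\}$ and
$$
W_D=\big\{y\in\T:\nu(B(y,2^{-D}))\ge2^{-(1-2\xi)D}\big\}.
$$
This set is covered by at most $2^{(1-2\xi)D}$ arcs of length $4\cdot2^{-D}$. Since $1-2\xi>\alpha_1$, we have $\nu(\T\setminus W_D)\to0$. Choose $D_0\ge3$ such that
$$
\nu(\T\setminus W_D)\le\gamma\zeta/8,\qquad20(b+1)2^{-\xi D}\le\tfrac12\qquad\text{for all }D\ge D_0.
$$
Let $D$ and $\varepsilon$ be given by Theorem \ref{th:inverse} for $\xi$ and $D_0$.

For $0\le s<\ell$, let $n_s$ be the largest integer with $b^{n_s}\le2^{sD}$. Call $s$ \emph{bad} for $y$ if $T_b^{n_s}y\notin W_D$. Let $\mathcal G$ be the set of points with at most $\gamma\ell/8$ bad indices. By invariance and Markov's inequality, $\nu(\T\setminus\mathcal G)\le\zeta$.

Suppose that the asserted inequality fails for some $Z$ and $P$ as in the statement. Let $Z'$, $R_s$ and $\mathcal S$ be given by Theorem \ref{th:inverse}. Then $|\mathcal S|\ge(\gamma-\xi)\ell\ge\gamma\ell/2$. For each $z\in Z'$, choose $y(z)\in\mathcal G$ within $\delta$ of $z$.

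Fix $s\in\mathcal S$ and an arc $I$ of length $2^{-sD}$ in the rotated dyadic grid that meets $Z'$. Its \emph{children} are the $R_s$ grid arcs of length $2^{-(s+1)D}$ in $I$ that meet $Z'$. The map $T_b^{n_s}$ expands by a factor between $2^{sD}/b$ and $2^{sD}$. So the part of $T_b^{-n_s}W_D$ within $\delta$ of $I$ is covered by at most $5\cdot2^{(1-2\xi)D}$ arcs of length $4b\,2^{-(s+1)D}$. The number of children that come within $\delta$ of these arcs is at most
$$
20(b+1)2^{(1-2\xi)D}\le\tfrac12\,2^{(1-\xi)D}\le\tfrac12R_s.
$$
By Theorem \ref{th:inverse}(i), all children contain the same number of points of $Z'$. Hence $s$ is bad for $y(z)$ for at least half of the points $z\in Z'$.

Averaging over $s\in\mathcal S$, we find a point $y(z)$ with at least $|\mathcal S|/2\ge\gamma\ell/4$ bad indices. This contradicts $y(z)\in\mathcal G$.
\end{proof}

\subsection{Proof of Proposition \ref{pro:positive}}

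Suppose that $(\mu,\nu,f,\sigma)$ is an overlap as in the statement. We lift $J$ and $f(J)$ to real intervals.

\medskip
\noindent\textbf{Step 1: Parameters and linearization.}
Apply Lemma \ref{lem:flattening} with $\gamma=\alpha_0^2/8$ and $\zeta=\sigma(\T)/4$ to obtain $D$ and $\varepsilon$. Put
$$
\theta=\min\{\varepsilon/20,\ \alpha_0^2/64\}.
$$
Let $\ell$ be large, and let $\delta$ and $\mathcal G$ be as in that lemma. The constants implied by $O(\cdot)$, $\lesssim$ and $\asymp$ below do not depend on $\ell$.

Define integers $k,m,j$ and a number $\rho$ by
$$
a^{-k}\le\delta<a^{-k+1},\qquad m=\lfloor\alpha_0k/4\rfloor,\qquad\rho=b^ja^{-2k}\in[1,b).
$$
Every $x\in\supp\sigma$ can be written uniquely as
$$
x=u+a^{-2k}(N+w+v),
$$
where $u\in a^{m-2k}\Z$, $N\in\{0,\dots,a^m-1\}$, $w\in a^{-k}\Z\cap[0,1)$ and $0\le v<a^{-k}$. Thus $u$, $(u,N)$ and $(u,N,w)$ label the cylinders $C_{2k-m}(x)$, $C_{2k}(x)$ and $C_{3k}(x)$, while $w$ labels $C_k(T_a^{2k}x)$. For large $\ell$ we have $[u,x]\subset J$.

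Put $t=\rho f'(u)$ and $y(x)=T_b^j(f(x))$. Then $|t|\asymp1$, $|x-u|\le\delta$, and $b^j|x-u|^2\lesssim a^{2m-2k}\le\delta$. Taylor's formula gives
\begin{equation}\label{eq:taylor}
y(x)=b^jf(u)+tN+tw+O(\delta)\pmod1.
\end{equation}

\medskip
\noindent\textbf{Step 2: Good points.}
Put $K=a^{\theta k}$. Call $x\in\supp\sigma$ \emph{good} if $d=d_\mu(x)$ exists, lies in $[\alpha_0,\alpha_1]$, and the following hold.
\begin{enumerate}[label=(G\arabic*)]
\item $K^{-1}a^{-di}\le\mu(C_i(x))\le Ka^{-di}$ for $i\in\{k,\,2k-m,\,2k,\,3k\}$.
\item $\mu(C_k(T_a^{2k}x))\ge K^{-1}a^{-dk}$.
\item $\nu(B(y(x),\delta))\ge K^{-1}a^{-dk}$ and $y(x)\in\mathcal G$.
\item $\|qt\|\ge3\delta$ for all integers $1\le q<a^m$.
\end{enumerate}

By Lemma \ref{lem:dimension}(i), condition (G1) fails on a set of $\sigma$-measure $o(1)$ as $\ell\to\infty$. The same is true of (G2), because $T_a^{2k}\sigma\le\mu$ and $d_\mu$ is invariant. We also have $T_b^jf\sigma\le\nu$, and $d_\nu(y(x))=d_\mu(x)$ almost everywhere by \eqref{eq:same-dimension}. So (G3) fails on a set of $\sigma$-measure at most $\zeta+o(1)$.

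If (G4) fails, then $\rho f'(x)$ is within $O(\delta)$ of one of $O(a^{2m})$ rationals. Since $|f''|$ is bounded away from zero on $J$, this confines $x$ to $O(a^{2m})$ cylinders of level $k$. A cylinder of level $k$ that contains a point satisfying (G1) has mass at most $Ka^{-\alpha_0k}$. So the points that satisfy (G1) but not (G4) have total mass $O(a^{2m}Ka^{-\alpha_0k})=o(1)$.

Thus, for large $\ell$, the good points have $\sigma$-measure at least $\sigma(\T)/2$. By pigeonholing, there is $\alpha\in[\alpha_0,\alpha_1]$ such that the set $E$ of good points with $\alpha\le d_\mu(x)\le\alpha+\theta/3$ has $\mu(E)\gtrsim1$. On $E$, the estimates in (G1)--(G3) hold with $\alpha$ in place of $d$ and $K^2$ in place of $K$.

\medskip
\noindent\textbf{Step 3: Counting digit blocks.}
Choose a cylinder $C$ of level $2k-m$ with $\mu(E\cap C)\gtrsim\mu(C)>0$. This fixes $u$ and $t$, and
$$
K^{-2}a^{-\alpha(2k-m)}\lesssim\mu(E\cap C)\le\mu(C)\le K^2a^{-\alpha(2k-m)}.
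$$
Let $\Gamma$ be the set of pairs $(N,w)$ that come from points of $E\cap C$. Let $\Gamma_1$ and $\Gamma_2$ be its projections to the first and second coordinates. Comparing masses by means of (G1) and (G2), we obtain
\begin{equation}\label{eq:counts}
K^{-4}a^{\alpha m}\lesssim|\Gamma_1|\le K^4a^{\alpha m},\qquad
|\Gamma|\gtrsim K^{-4}a^{\alpha(m+k)},\qquad
|\Gamma_2|\le K^2a^{\alpha k}.
\end{equation}

\medskip
\noindent\textbf{Step 4: A convolution that does not flatten.}
For $y\in\T$, let $[y]$ be a nearest point of $\delta\Z/\Z$. Put
$$
p_N=[b^jf(u)+tN],\qquad P=\{-p_N:N\in\Gamma_1\},\qquad Z=\{[y(x)]:x\in E\cap C\}.
$$
By (G4), the points $p_N$ are distinct. So for large $\ell$,
\begin{equation}\label{eq:P}
|P|=|\Gamma_1|\gtrsim a^{(\alpha_0^2/4-4\theta)k},\qquad\text{and hence}\qquad|P|\ge\delta^{-\gamma}.
\end{equation}
By (G3), each $z\in Z$ is within $\delta$ of a point of $\mathcal G$, and $\nu(B(z,2\delta))\ge K^{-2}a^{-\alpha k}$. These balls have bounded overlap, so
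$$
|Z|\lesssim K^2a^{\alpha k}.
$$

For each $(N,w)\in\Gamma$, choose a corresponding point $x\in E\cap C$, and form the pair $([y(x)],-p_N)\in Z\times P$. By \eqref{eq:taylor},
$$
[y(x)]-p_N=tw+O(\delta)\pmod1.
$$
So all these sums lie in a set $H\subset\delta\Z/\Z$ with $|H|\lesssim|\Gamma_2|$. The pair determines $N$, and it determines $tw$ modulo one up to $O(\delta)$. Since $|t|\asymp1$ and $a^{-k}\asymp\delta$, each pair arises from $O(1)$ elements of $\Gamma$. By the Cauchy--Schwarz inequality,
$$
|\Gamma|\lesssim\sum_{h\in H}(\one_Z*\one_P)(h)\le|H|^{1/2}\,\|\one_Z*\one_P\|_2.
$$
By \eqref{eq:counts}, we have $|\Gamma|\gtrsim K^{-8}a^{\alpha k}|P|$. Therefore
$$
\frac{\|\one_Z*\one_P\|_2}{|Z|^{1/2}|P|}\gtrsim\frac{K^{-8}a^{\alpha k}}{|H|^{1/2}|Z|^{1/2}}\gtrsim K^{-10}\asymp\delta^{10\theta}.
$$
Since $10\theta\le\varepsilon/2$, the left side exceeds $\delta^\varepsilon$ for large $\ell$. Together with \eqref{eq:P}, this contradicts Lemma \ref{lem:flattening}. This proves Proposition \ref{pro:positive}, and with it Theorem \ref{th:main}. \qed

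\end{document}
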